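\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Twists of $GL(n)$ $L$-functions beyond the large sieve]{Periodic twists and the second moment of $GL(n)$ $L$-functions beyond the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a Hecke--Maass cusp form $\pi$ for $SL(n,\Z)$, where $n\geq3$. Suppose that $T\geq(MT)^\eta$, or that $M$ has a divisor between $(MT)^\eta$ and $(MT)^{1/(10n)}$. We prove that
$$
\sideset{}{^\star}\sum_{\chi\bmod M}\int_{-T}^T\left|L\left(\tfrac12+it,\pi\otimes\chi\right)\right|^2\mathrm dt\ll_{\pi,\eta}(MT)^{\frac n2-\delta}
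$$
for some $\delta=\delta(n,\eta)>0$. This follows from a power saving in sums of the coefficients of $\pi$ against an arbitrary function of period $M$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\geq3$ and a Hecke--Maass cusp form $\pi$ for $SL(n,\Z)$, with Hecke eigenvalues $\lambda(m)$. For a primitive character $\chi$ modulo $M$ and $|t|\leq T$, where $T\geq1$, the function
$$
L(s,\pi\otimes\chi)=\sum_{m=1}^\infty\lambda(m)\chi(m)m^{-s}
$$
has analytic conductor $O(Q^n)$ at $s=\frac12+it$. Here and throughout $Q=MT$. The large sieve bounds its second moment over $\chi$ and $t$ by $Q^{n/2+\varepsilon}$. One character attaining the convexity bound on a unit interval would already contribute this much. So a power saving in the moment implies subconvexity, while the converse would require an individual saving of more than $Q^{1/2}$.

For $n=3$ and general $\pi$, Munshi broke convexity first for factorable moduli \cite{Mu2} and then for prime moduli \cite{Mu4}. More general periodic twists are treated in \cite{KLMS} and \cite{LM}. Power savings in the second moment for $n=3$ and $M=1$ were obtained in \cite{Pal} and \cite{DLY}, following \cite{ALM}. For general $n$, Nelson \cite{N} proved subconvexity when $M=1$, and Hu and Nelson \cite{HN2} when $M$ is a square. Their savings are far too small to improve the moment. We improve it in every rank. Call the pair $(M,T)$ \emph{$\eta$-factorable} if
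$$
T\geq Q^\eta,\qquad\text{or}\qquad M\text{ has a divisor }M_1\text{ with }Q^\eta\leq M_1\leq Q^{1/(10n)}.
$$

\begin{theorem}\label{thm1}
For $n\geq3$ and $\eta>0$ there is $\delta=\delta(n,\eta)>0$ such that, for all $\eta$-factorable $(M,T)$,
$$
\sideset{}{^\star}\sum_{\chi\bmod M}\int_{-T}^T\left|L\left(\tfrac12+it,\pi\otimes\chi\right)\right|^2\mathrm dt\ll_{\pi,\eta}Q^{\frac n2-\delta},
$$
where the sum is over primitive characters. The same bound holds for the sum over $\chi$ at any single $t\in[-T,T]$.
\end{theorem}

The proof uses nothing about characters except their period. Let $K(a,y)$ be a function on $(\Z/M\Z)\times\R$, smooth in $y$ and supported in $1\leq y\leq2$, with
\begin{equation}\label{K}
\partial_y^jK(a,y)\ll_jT^j\qquad(j\geq0).
\end{equation}
Put $\|K\|_N^2=\sum_m|K(m,m/N)|^2$.

\begin{theorem}\label{thm2}
For $n\geq3$ and $\eta>0$ there is $\delta=\delta(n,\eta)>0$ such that, for all $\eta$-factorable $(M,T)$, all $N\geq Q^{n/2-\delta}$ and all $A>0$,
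$$
\sum_m\lambda(m)K\left(m,\frac mN\right)\ll N^{\frac12-\delta}\|K\|_N+N^{-A}.
$$
The implied constant depends on $\pi$, $\eta$, $A$ and the constants in \eqref{K}.
\end{theorem}

In particular the sum is $O(N^{1-\delta})$ for every bounded periodic twist, such as an additive character or a bounded trace function. If $(M,1)$ is $\eta$-factorable and $M^{n/2-\delta}\leq N$, then smooth sums of $\lambda(m)$ of length $N$ cancel in almost all classes modulo $M$.

The hypothesis holds for every modulus once $T$ exceeds a small power of $M$. For $T=1$ it holds outside a set of moduli of upper density $O(n\eta)$, and nothing is required of $M/M_1$. We do not reach the case in which $T$ is bounded and $M$ is a prime or a product of a few large primes. Our $\delta$ is exponentially small in $1/\eta$.

As in \cite{Mu2}, the gain comes from singling out one factor of the conductor. However, we use neither the circle method nor Voronoi summation. We write the sum as the inner product of a vector in $\pi$ with a Poincar\'e series $\sum_vF_v$, indexed by primitive lattice vectors. Cauchy's inequality returns the trivial bound, so it is enough to show that the $F_v$ are nearly orthogonal. We give the vector level $\mu^2$ at an auxiliary product $\mu$ of small primes, coprime to $M$. At this level periodicity becomes a symmetry: a short lattice vector defines a flow on $GL(n,\Z/\mu^2\Z)$ which almost fixes $F_v$. Minkowski's theorem just fails to give a short enough vector, and the factor $M_1$, or $T$, supplies the missing margin. Finally, van der Corput differencing for operators and Weil's bound show that the flows attached to different $v$ are incompatible.

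Our local vectors are of the microlocalized type of \cite{NV}, used at finite places in \cite{Ma} and \cite{HN1}. The plan of saving from the transversality of translates of a period is that of \cite{N}, \cite{Ma} and \cite{HN1}. The differencing is modelled on \cite{HB} and \cite{GR}.

\section{Preliminaries}

We write $Q^{-\infty}$ for a quantity which is $O_A(Q^{-A})$ for every $A$, and $\E$ for an average over a finite set. We may assume that $Q$ is large. Put $\theta=1/(n^2+1)$. The Satake parameters of $\pi$ satisfy $|\alpha_i(p)|\leq p^{1/2-\theta}$ by \cite{LRS}. Rankin--Selberg theory gives
\begin{equation}\label{RS}
\sum_{m\leq X}|\lambda(m)|^2\leq\sum_{m\leq X}\lambda_{\pi\times\tilde\pi}(m)\ll X.
\end{equation}

Vectors are rows, with standard basis $e_1,\dots,e_n$. Let $G=GL(n)$, with centre $Z$, upper unipotent subgroup $U$ and lower triangular subgroup $\bar B$. Let $\cP$ consist of the matrices with last row $e_n$. Put $a(y)=\diag(y,1,\dots,1)$ and $\delta_G(b)=\prod_{i<j}|b_{ii}/b_{jj}|$. The letter $p$ may denote the place $\infty$. Let $\cK_\infty=O(n)$ and $\cK_p=G(\Z_p)$, with principal congruence subgroups $\cK_p(s)$. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e(x)=e^{2\pi ix}$, and set $\psi(u)=\psi(u_{12}+\dots+u_{n-1,n})$ on $U$.

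We recall some standard facts about Whittaker models (see \cite{C}). The component $\pi_p$ is the space of smooth functions with $f(bg)=\delta_G(b)^{-1/2}\alpha(b)f(g)$ for $b\in\bar B$, where $\alpha(b)=\prod\alpha_i(b_{ii})$. The Whittaker function of $f$ is $W_f(g)=\int_Uf(ug)\bar\psi(u)\mathrm du$. This integral needs no regularization when $f(\cdot\,g)$ is supported on $\bar B$ times a compact subset of $U$. For diagonal $d$,
\begin{equation}\label{jacquet}
W_f(dg)=\delta_G(d)^{1/2}\alpha(d)\int_Uf(ug)\bar\psi(dud^{-1})\,\mathrm du.
\end{equation}
The norm $\|W_p\|^2=\int_{U\backslash\cP}|W_p(h)|^2\mathrm dh$, with $\mathrm dh$ right invariant, is invariant under all of $G(\Q_p)$ by \cite{Be} and \cite{Ba}. On $ZU\backslash G$ we use the measure $|\det h|^{-1}\mathrm dh\,\mathrm dk$ in the coordinates $g=hk$, $h\in\cP$, $k\in\cK_p$. At finite places the integral points have volume one.

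Let $S$ be a finite set of places containing $\infty$. Take $W=\prod W_p$, with $W_p$ spherical and $W_p(1)=1$ for $p\notin S$, so that $W_p(a(p^j))=\lambda(p^j)p^{-j(n-1)/2}$. Put $\|W\|=\prod_{p\in S}\|W_p\|$. Suppose that $\Phi$ is $Z(\A)$-invariant with $\Phi(ug)=\psi(u)\Phi(g)$, and is either $W$ or bounded with compact support modulo $Z(\A)U(\A)$. Set
$$
\Phi^\sharp(g)=\sum_{\gamma\in U(\Q)\backslash\cP(\Q)}\Phi(\gamma g).
$$
Integrating over one column of $U$ at a time shows that the $\psi$-Fourier coefficient of $\Phi^\sharp$ is $\Phi$. The function $\phi=W^\sharp$ is a cusp form on $\cX=Z(\A)G(\Q)\backslash G(\A)$.

We integrate over $\cX$ by taking $g=(g_\infty,k)$, where $k\in G(\hat\Z)$ and $g_\infty$ runs over a fundamental domain for $G(\Z)$ in $\{|\det|=1\}$. The cosets $Z(\Q)\cP(\Q)\backslash G(\Q)$ are represented by matrices $\gamma_v\in G(\Z)$ with last row $v$, where $v$ runs over primitive vectors up to sign. If $\gamma_vg\in Z(\A)h\prod\cK_p$ with $h\in\cP(\A)$, then $|\det h|=|vg_\infty|^{-n}$. Unfolding gives
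\begin{equation}\label{unfold}
\int_\cX\sum_v\Phi_1^\sharp(\gamma_vg)\overline{\Phi_2^\sharp(\gamma_vg)}\,\mathrm dg=\int_{Z(\A)U(\A)\backslash G(\A)}\Phi_1\overline{\Phi_2}.
\end{equation}
A cutoff in $|\det h|$ may be inserted on both sides.

\begin{lemma}\label{lattice}
Let $\mathcal L\subset\hat\Z^n$ be a subgroup whose index $I$ is composed of primes in $S$. Let $\mathcal N_{\mathcal L}(g,X)$ count the primitive vectors of length at most $X$ in the lattice $\{xg_\infty:x\in\Z^n,\ xk\in\mathcal L\}$. For all $X>0$,
$$
\int_\cX|\phi(g)|^2\mathcal N_{\mathcal L}(g,X)\,\mathrm dg\ll_\pi X^nI^{-1}\|W\|^2.
$$
In particular $\int_\cX|\phi|^2\ll_\pi\|W\|^2$.
\end{lemma}

\begin{proof}
Translation at the primes in $S$ preserves $\|W\|$, so after rescaling we may take $\mathcal L=\hat\Z^n$. Apply \eqref{unfold} with the cutoff $|\det h|\geq X^{-n}$. By Shintani's formula, the integral of $\prod_{p\notin S}|W_p|^2$ over the part of $U\backslash\cP$ where $|\det|=1/m$ is at most $\lambda_{\pi\times\tilde\pi}(m)/m$. Hence our integral is
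$$
\ll\iint|W_S(hk)|^2|\det h|^{-1}\sum_{m\leq X^n|\det h|}\lambda_{\pi\times\tilde\pi}(m)\,\mathrm dh\,\mathrm dk\ll X^n\|W\|^2,
$$
the integration being over the places in $S$. The last claim holds because every unimodular lattice has a nonzero vector of length $O(1)$.
\end{proof}

We end this section by deducing Theorem \ref{thm1} from Theorem \ref{thm2}. Let $D_N(\chi,t)=\sum\lambda(m)\chi(m)m^{-it}V(m/N)$, for a suitable smooth $V$ supported in $[1,2]$. The approximate functional equation \cite[Chapter 5]{IK} and a dyadic partition give
$$
\left|L\left(\tfrac12+it,\pi\otimes\chi\right)\right|^2\ll Q^{O(\varepsilon)}\sum_{N\leq Q^{n/2+\varepsilon}}\frac1N\int_{|u|\leq Q^\varepsilon}|D_N(\chi,t+u)|^2\mathrm du+Q^{-\infty},
$$
with $O(\log Q)$ values of $N$. Put $T'=2TQ^\varepsilon$, so that $(M,T')$ is $\eta/2$-factorable. Both assertions reduce to a bound for $\mathcal M/N$, where $\mathcal M=\sum_\chi\int_{-T'}^{T'}|D_N|^2\mathrm dt$. The large sieve gives $\mathcal M/N\ll MT'+N$, which suffices for $N\leq(MT')^{n/2-\delta}$. For larger $N$ take
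$$
K(a,y)=V(y)\sum_\chi\chi(a)\int_{-T'}^{T'}\overline{D_N(\chi,t)}(Ny)^{-it}\mathrm dt.
$$
Then $\mathcal M=\sum\lambda(m)K(m,m/N)$, and the dual large sieve gives $\|K\|_N^2\ll N\mathcal M$. After division by a fixed power of $Q$, the function $K$ satisfies \eqref{K} with $T'$ in place of $T$. So $\mathcal M\ll N^{1-\delta}\mathcal M^{1/2}+1$, whence $\mathcal M/N\ll N^{1-2\delta}$.

\section{Application of the Whittaker expansion}

We turn to Theorem \ref{thm2}. Enlarging $T$ keeps the pair $\eta/2$-factorable. So, after decreasing $\eta$, we may assume that $N\leq Q^{n/2}$ and $\eta\leq1/(10n)$. Put $(r,\rho)=(1,Q^{\eta/2})$ if $T\geq Q^\eta$, and $(r,\rho)=(M_1,1)$ otherwise. With $Y=r\rho$ we have
$$
r\mid M,\qquad\rho^2\leq T,\qquad Q^{\eta/2}\leq Y\leq Q^{1/(10n)}.
$$
Let $\ell=\lceil36/\eta\rceil$ and $\sigma=2^{-\ell-2}$, and define $P$ by $(P^\ell Y)^{n(n-1)}P^{4n}=rQ^{n/2}$. Then
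\begin{equation}\label{sizes}
P^{24n}\leq Y,\qquad P^\ell\geq Y^4.
\end{equation}
The first inequality follows from $P^{\ell n(n-1)}\leq Q^{n/2}$, and the second then follows from $Q^{n/2}\geq Y^{5n^2}$. In particular $P$ exceeds a fixed power of $Q$. Choose $\ell$ distinct primes in $[P,2P]$ not dividing $M$. Let $\mu$ be their product, and put $s=\mu r$.

\begin{proposition}\label{prop}
For $Q^{n/2}P^{-n}\leq N\leq Q^{n/2}$ we have
$$
\mathcal S(N):=\sum_{(m,s)=1}\lambda(m)K\left(m,\frac mN\right)\ll N^{\frac12+\varepsilon}P^{-\sigma}\|K\|_N+Q^{-\infty}.
$$
\end{proposition}

To deduce Theorem \ref{thm2}, let $N\geq Q^{n/2}/P$ and write $m=m_1m_2$ with $m_1\mid s^\infty$ and $(m_2,s)=1$. By \eqref{RS} and the bound for the Satake parameters,
$$
\sum_{m\leq2N,\ m_1>P}|\lambda(m)|^2\ll NP^{-\theta}\sum_{m_1\mid s^\infty}\frac{|\lambda(m_1)|^2}{m_1^{1-\theta}}\ll N^{1+\varepsilon}P^{-\theta}.
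$$
Cauchy's inequality therefore disposes of the terms with $m_1>P$. For $m_1\leq P$ apply the proposition to $K(m_1a,y)$ at length $N/m_1$, and use $\sum_{m_1\mid s^\infty}|\lambda(m_1)|m_1^{-1/2}\ll Q^\varepsilon$. It remains to prove the proposition.

Let $S$ consist of $\infty$ and the primes dividing $s$. For $p\in S$ put $\epsilon_p=r$ if $p\mid r$, and $\epsilon_p=1$ otherwise. Put $s_p=s$ for finite $p$, and $s_\infty=1/\rho$. Let $\tau$ be the matrix with subdiagonal $(\epsilon_p,1,\dots,1)$ and all other entries zero. Define
\begin{gather*}
d_p=\diag(\epsilon_ps_p^{2-2n},s_p^{4-2n},\dots,s_p^{-2},1),\qquad\vartheta(g)=\psi_p(\tr(\tau g)/s_p^2),\\
z(c_1,\dots,c_{n-1})=1+c_{n-1}\tau+\dots+c_2\tau^{n-2}+c_1e_n^{\mathsf t}e_1.
\end{gather*}
Then $\vartheta(u)=\psi_p(d_pud_p^{-1})$ on $U$. The matrix $z(c)$ is lower unipotent, commutes with $\tau$, and has last row $(c,1)$.

\begin{lemma}\label{finite}
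For $p\mid s$ there is a Whittaker function $W_p$ such that $W_p(gjz)=\vartheta(j)W_p(g)$ for $j\in\cK_p(s)$ and $z\in z(\Z_p^{n-1})$. Its restriction to $\cP$ is supported on $Ua(\Q_p^\times)d_p(\cK_p(s)\cap\cP)$, and
$$
W_p(a(y)d_p)=\begin{cases}1_{1+p\Z_p}(y)&\text{if }p\mid\mu,\\ \alpha_1(y)|y|^{(n-1)/2}1_{\Z_p}(y)&\text{if }p\mid r.\end{cases}
$$
\end{lemma}

\begin{proof}
The function $\vartheta$ is a character of $\cK_p(s)$. It is trivial on $\bar B\cap\cK_p(s)$ and invariant under conjugation by $z$. So there is $f\in\pi_p$ supported on $\bar B\cK_p(s)$ and equal to $\vartheta$ on $\cK_p(s)$, and it has the stated transformation law. Let $W_p$ be the multiple of $W_f$ with $W_p(d_p)=1$. By \eqref{jacquet}, $W_p(a(y)d_p)$ is $\alpha_1(y)|y|^{(n-1)/2}$ times the mean of $\psi_p(\epsilon_p(1-y)x/s^2)$ over $x\in s\Z_p$. This gives the formula.

Now suppose that $W_p(d_pg)\neq0$, with $g$ in the upper left $GL(l)$ and $2\leq l\leq n-1$. Let $j$ differ from $1$ by a vector $x\in s\Z_p^l$ placed at the top of column $l+1$. Then $gjg^{-1}\in U$, so $\vartheta(gjg^{-1})=\vartheta(j)$. As $x$ is arbitrary, row $l$ of $g$ is congruent to $e_l$ modulo $s$. Hence $g\in U\cdot GL(l-1)\cdot(\cK_p(s)\cap\cP)$. Descending from $l=n-1$ gives the support.
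\end{proof}

\begin{lemma}\label{real}
Put $\nu=n(n-1)/2$. There are a constant $c_0>0$, depending only on $\pi$, and a Whittaker function $W_\infty$ with the following properties. We have $\|W_\infty\|^2\ll\delta_G(d_\infty)^{-1}\rho^\nu$. If $b\in\bar B$, $\|b-1\|\leq c_0/\rho$ and $|c|\leq c_0$, then $\operatorname{Re}W_\infty(d_\infty bz(c))\gg1$.
\end{lemma}

\begin{proof}
Let $f$ be supported on $\bar BU$, with $f(u)=\vartheta(u)\beta_0(\rho(u-1))$. Here $\beta_0\geq0$ is smooth, equals $1$ near $0$, and is supported in a ball of radius $c_0$. Put $g=bz(c)$ and $u=1+A$. Then $f(ug)$ vanishes unless $\|A\|\ll c_0/\rho$. In that range $g^{-1}ug=b'u'$ with $b'\in\bar B$ and $u'\in U$, where $b'=1+O(\|A\|)$ and $u'-1$ is the strictly upper part of $g^{-1}Ag$ up to $O(\|A\|^2)$. Since $g\tau g^{-1}=\tau+O(c_0/\rho)$, we find
$$
f(ug)\bar\vartheta(u)=(1+O(c_0))\beta_0(\rho(u'-1)).
$$
For small $c_0$ the integral of this over $U$ has real part $\gg\rho^{-\nu}$. By \eqref{jacquet}, the function $W_\infty=\rho^\nu\delta_G(d_\infty)^{-1/2}\alpha(d_\infty)^{-1}W_f$ satisfies the lower bound.

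The norm $\|W_f\|$ is a fixed multiple of the unitary norm $\|f\|$, so we need $\|f\|^2\ll|\alpha(d_\infty)|^2\rho^{-\nu}$. By \cite{V}, $\pi_\infty$ is unitarily induced from unitary characters and complementary series of $GL(2)$. We order the $\alpha_i$ so that each complementary series occupies adjacent positions, with real exponents $(\sigma_i,-\sigma_i)$ and $0<\sigma_i<\frac12$. Its norm is $\int|\hat f(\xi)|^2|\xi|^{2\sigma_i}\mathrm d\xi$, the Fourier transform being taken along the corresponding root subgroup. The induced norm is the integral over the remaining coordinates of $U$. Each derivative of $f$ costs $O(\rho^2)$, and its support in $U$ has volume $O(\rho^{-\nu})$. Thus $\|f\|^2\ll\rho^{-\nu}\prod\rho^{4\sigma_i}=\rho^{-\nu}|\alpha(d_\infty)|^2$.
\end{proof}

These lemmas fix $W$ and $\phi$. Next we define a test function. At each place choose sets $\mathcal J_p$, $\mathcal Z_p$ and a function $\omega_p$ as follows.
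\begin{itemize}
\item For $p\notin S$ take $\mathcal J_p=\cK_p$, $\mathcal Z_p=\{1\}$, $\omega_p=1_{\Z_p}$, and put $d_p=1$, $\vartheta=1$.
\item For $p\mid s$ take $\mathcal J_p=\cK_p(s)\cap\cP$ and $\mathcal Z_p=z(\Z_p^{n-1})$. Take $\omega_p=1_{1+p\Z_p}$ if $p\mid\mu$, and $\omega_p=1_{\Z_p^\times}$ if $p\mid r$.
\item Let $\mathcal J_\infty$ consist of the $j\in\bar B\cap\cP$ with $j_{11}=1$ and $\|j-1\|\leq c_0/(3\rho)$. Take $\mathcal Z_\infty=\{z(c):|c|\leq c_0\}$ and $\omega_\infty(y)=\omega_0(\rho(y-1))$, where $\omega_0\geq0$ is a fixed nonzero smooth function supported in $[-c_0/3,c_0/3]$.
\end{itemize}
For $t\in Z$, $u\in U$, $j\in\mathcal J_p$ and $z\in\mathcal Z_p$ set
$$
\Phi_p(t\,u\,a(y)\,d_p\,j\,z)=\psi_p(u)|y|^{(n-1)/2}\omega_p(y)\vartheta(j),
$$
and let $\Phi_p$ vanish elsewhere. This is well defined: for $p\notin S$ because $y$ is integral, for $p\mid s$ because it is a restriction of $W_p$, and at $\infty$ because the factorization is unique. For $p\mid\mu$ it is $W_p$ restricted to the matrices whose last row is proportional to a vector in $\Z_p^{n-1}\times\{1\}$, so it transforms by $\vartheta$ under $\cK_p(p)$. With $m=\prod_{p\notin S}|y_p|^{-1}$, put
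$$
\Phi=\overline{K(m,m/N)}\prod_p\Phi_p,\qquad F_v(g)=\Phi^\sharp(\gamma_vg).
$$
Finally let
$$
\Delta=\prod_p|\det d_p|=\frac{(s\rho)^{n(n-1)}}r,\qquad R=\left(\frac N\Delta\right)^{1/n},\qquad\mathcal A=\prod_{p\in S}\int_{ZU\backslash G}|\Phi_p|^2.
$$
By the choice of $P$ we have $P^3\ll R\ll P^4$.

\begin{lemma}\label{period}
We have $\mathcal A^{\pm1}\ll Q^{O(1)}$, and
$$
\mathcal A\,|\mathcal S(N)|\ll\Bigl|\int_\cX\phi\sum_v\overline{F_v}\Bigr|,\qquad\int_\cX\sum_v|F_v|^2\leq\mathcal A\|K\|_N^2,\qquad\|W\|^2\ll Q^\varepsilon\Delta\mathcal A.
$$
\end{lemma}

\begin{proof}
For $p\notin S$ the coset of $a(p^j)\cK_p$ has measure $p^{j(n-1)}$. So by \eqref{unfold} the first integral equals $\mathcal S(N)\prod_{p\in S}\int W_p\overline{\Phi_p}$. The product has modulus $\gg\mathcal A$ by Lemmas \ref{finite} and \ref{real}. The second claim also follows from \eqref{unfold}.

In the coordinates $g=hz(c)$, the measure on $ZU\backslash G$ is $|\det h|^{-1}\mathrm dh\,\mathrm dc$ times a constant, which lies in $[1-1/p,1]$ for finite $p$. Hence $\Delta\mathcal A=Q^{o(1)}\prod_{p\in S}\Omega_p$, where $\Omega_p$ is the measure of the support of $\Phi_p$ in $U\backslash\cP$. These measures are polynomially bounded above and below. For $p\mid\mu$ we have $\|W_p\|^2=\Omega_p$. For $p\mid r$ we have $\|W_p\|^2=\Omega_p\sum_{j\geq0}|\alpha_1(p)|^{2j}p^{-j}\ll\Omega_p$. At infinity $\Omega_\infty\asymp\delta_G(d_\infty)^{-1}\det(d_\infty)\rho^{-\nu}=\delta_G(d_\infty)^{-1}\rho^\nu$, and Lemma \ref{real} applies.
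\end{proof}

Lemmas \ref{lattice} and \ref{period} with Cauchy's inequality recover the trivial bound for $\mathcal S(N)$. We need cancellation in the sum over $v$.

\section{Periodicity and flows}\label{flows}

In this section and the next, fix $g_\infty$ such that $\Z^ng_\infty$ has no nonzero vector shorter than $P^{-1/n}$. Fix also $k_p$ for all $p\nmid\mu$, and a line $E_p\subset\F_p^n$ for each $p\mid\mu$. We regard each $F_v$ as an element of
$$
\mathcal H=\bigotimes_{p\mid\mu}\mathcal H_p,\qquad\mathcal H_p=L^2\bigl(\{k\in G(\Z/p^2\Z):E_pk=\F_pe_1\}\bigr).
$$

Suppose that $F_v(g)\neq0$. Looking at the last row, we have $vg_p=t_pe_nz_p$ for $p\in S$, with $z_p\in\mathcal Z_p$ and with $t_p$ a unit for finite $p$. Comparing determinants gives $|t_\infty|\asymp R$. In particular $|vg_\infty|\ll R$. Put $t_p=1$ and $z_p=1$ outside $S$. To $x\in\Z^n$ we attach the coordinates
$$
w=t^{-1}xgz^{-1}\in\A^n.
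$$

The $x$ with $w_1\in r\Z_p$ for all $p\mid r$ form a lattice $\Lambda$ of index $r$ containing $v$. The real coordinates $(w_1,\dots,w_{n-1})$ embed $\Lambda/\Z v$ in $\R^{n-1}$ with covolume $r|t_\infty|^{-n}$. By Minkowski's theorem there is $x=x(v)$, primitive in $\Lambda/\Z v$, whose real coordinates satisfy
\begin{equation}\label{mink}
w_1\ll\beta,\qquad w_2,\dots,w_{n-1}\ll\rho\beta,\qquad\text{where }\beta^{n-1}=r\rho^{2-n}R^{-n}.
\end{equation}
This choice does not depend on the $k_p$ with $p\mid\mu$. Put $L=(s\rho)^{2n-2}=(rN)^{2/n}R^{-2}$. Since $n\geq3$, we get from \eqref{sizes}
\begin{equation}\label{margin}
\frac{Q\beta}L\ll\frac Q{N^{2/n}}\,R\,r^{-\frac{n-2}{n(n-1)}}\rho^{-\frac{n-2}{n-1}}\ll P^6Y^{-\frac1{2n}}\leq P^{-6}.
\end{equation}
This is the margin supplied by factorability.

Let $p\mid\mu$. Let $J$ be the $(n-1)\times(n-1)$ matrix with ones on the superdiagonal and zeros elsewhere. Suppose that the last entry of $vk$ is a unit, so that $t$, $z$ and the coordinates $w$ of $x$ are defined at $p$. For $i\in\Z$ with $p\nmid1+iMw_1$, put
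$$
D=w_2J+w_3J^2+\dots+w_{n-1}J^{n-2},\qquad\kappa=\begin{pmatrix}1+iMw_1&0\\0&1-iMD\end{pmatrix}^{-1}.
$$
Comparing the rows of $\tau\kappa^{-1}$ and $\kappa^{-1}(\tau+iMe_2^{\mathsf t}w)$ shows that
\begin{equation}\label{conj}
\kappa\tau\kappa^{-1}=\tau+iMe_2^{\mathsf t}w\quad\text{outside the last column.}
\end{equation}
Also $\vartheta(\kappa)=\psi_p((n-2)iMw_2/s^2)$. Define an operator on $\mathcal H_p$ by
$$
(\Theta_{p,i}f)(k)=\psi_p\bigl(-(n-1)iMw_2/s^2\bigr)f(kz^{-1}\kappa z),
$$
with value $0$ where $\kappa$ is not defined.

The map $k\mapsto kz^{-1}\kappa z$ preserves $vk$ and the condition $E_pk=\F_pe_1$. It replaces $w$ by $w\kappa$, from which $w$ can be recovered one coordinate at a time. So it is injective, and $\Theta_{p,i}$ is a contraction. It has period $p^2$ in $i$. If $p\mid i$ then $\kappa\in\cK_p(p)$, and the transformation law of $\Phi_p$ gives
\begin{equation}\label{diagonal}
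\Theta_{p,i}F_v=\psi_p(-iMw_2/s^2)F_v\qquad(p\mid i).
\end{equation}
Put $\Theta_i=\bigotimes_{p\mid\mu}\Theta_{p,i}$.

\begin{lemma}\label{invariant}
We have $F_v\ll Q^{O(1)}$. There is $\zeta$ of modulus one such that
$$
\E_{i\in\mathcal I}\left(\|\Theta_iF_v-\zeta^iF_v\|+\|\Theta_i^*F_v-\zeta^{-i}F_v\|\right)\ll P^{-1/4}\|F_v\|+Q^{-\infty}
$$
whenever $\mathcal I=\Z\cap[1,P^4]$, or $\mathcal I=\{p_0,2p_0,\dots,p_0^2\}$ with $p_0\mid\mu$ prime.
\end{lemma}

\begin{proof}
Group the terms of $\Phi^\sharp$ into cosets of $a(\Q^\times)U(\Q)$. A coset can contribute only if it has a representative $\gamma$ with
\begin{equation}\label{sheet}
\gamma\gamma_vgz^{-1}t^{-1}=u\,a(y)\,d\,j,\qquad u\in U(\A),\quad y\in\R_{>0}\times\hat\Z^\times,\quad j\in\prod\mathcal J_p.
\end{equation}
Taking determinants gives $y_\infty\asymp1/N$. There are $Q^{O(1)}$ such cosets. Indeed, $\gamma\gamma_v$ is determined modulo $U(\Q)$ by the exterior products of its last $l$ rows, $1\leq l\leq n$. By \eqref{sheet} these have denominators dividing a fixed power of $s$, and have length $Q^{O(1)}$ after applying $g_\infty$. We obtain
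$$
F_v(g)=\sum_\gamma c_\gamma\sum_{\substack{m\in\Z,\ (m,r)=1\\my\equiv1\bmod\mu}}\overline{K(m,m/N)}\,\omega_\infty(my_\infty)\,\psi(mu_{12}),
$$
where $c_\gamma=y_\infty^{(n-1)/2}\psi(u_{23}+\dots+u_{n-1,n})\prod_p\vartheta(j_p)$. This proves the first claim.

Put $b=Ms^{2-2n}x(\gamma\gamma_v)^{-1}u\in\A^n$. Both $b_1$ and $b_2-b_1u_{12}$ are rational, so $\psi(b_1u_{12})=\psi(b_2)$. By \eqref{sheet}, $b\,a(y)\,d=Ms^{2-2n}wj^{-1}$. We read this identity at each place.
\begin{itemize}
\item For $p\notin S$ it gives $b\in M\Z_p^n$.
\item For $p\mid r$ we use $w_1\in r\Z_p$ and $r\mid M$. It gives $b_1\in M\Z_p$ and $b_2\equiv Mw_2/s^2\bmod\Z_p$.
\item For $p\mid\mu$ write $j_p=1+A$. It gives $b_1y\equiv Mw_1\bmod p$ and $b_2\equiv M(w_2-wAe_2^{\mathsf t})/s^2\bmod\Z_p$.
\item At infinity $wj^{-1}=w+O(\beta)$, since $j$ has last row $e_n$. By \eqref{mink} and \eqref{margin} it gives $Tb_1/N\ll P^{-6}$ and $b_2=M\rho^2w_2/L+\beta_\gamma$ with $\beta_\gamma\ll P^{-6}$.
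\end{itemize}
In particular $b_1$ is an integer multiple of $M$. Let $\zeta=\psi_\infty(M\rho^2w_2/L)\prod_{p\mid r}\psi_p(Mw_2/s^2)$. It depends neither on $\gamma$ nor on the $k_p$ with $p\mid\mu$.

Call $i$ regular at $k$ if $\kappa$ is defined for all $p\mid\mu$. For such $i$, passing from $k$ to $kz^{-1}\kappa z$ multiplies \eqref{sheet} on the right by $\kappa$. This does not change the set of cosets satisfying \eqref{sheet}. At $p\mid\mu$ it changes the congruence to $my\equiv1+iMw_1$. It also multiplies $c_\gamma$ by
$$
\vartheta(\kappa)\,\vartheta(\kappa^{-1}j_p\kappa)\,\bar\vartheta(j_p)=\vartheta(\kappa)\,\psi_p(iMwAe_2^{\mathsf t}/s^2).
$$
Here we used \eqref{conj} and the vanishing of the last row of $A$. Now substitute $m+ib_1$ for $m$. This restores the congruence, preserves $m$ modulo $M$, and produces the factor $\psi(ib_2)$, which cancels the term involving $A$. Thus $\Theta_iF_v(k)=\zeta^i\mathcal G(i)$, where
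$$
\mathcal G(i)=\sum_\gamma c_\gamma e(i\beta_\gamma)\sum_{\substack{(m,r)=1\\my\equiv1\bmod\mu}}\overline{K\left(m,\frac{m+ib_1}N\right)}\,\omega_\infty\bigl((m+ib_1)y_\infty\bigr)\psi(mu_{12}).
$$

This formula makes sense for real $i$. We have $\mathcal G(0)=F_v(k)$ and $\mathcal G^{(l)}\ll_lQ^{O(1)}P^{-6l}$, with the exponent $O(1)$ independent of $l$. So on $[0,P^5]$, up to any prescribed negative power of $Q$, the function $\mathcal G$ is a polynomial $q$ of bounded degree. The irregular $i$ lie in at most one class modulo each $p\mid\mu$. Hence among the regular integers in $[1,P^5]$ we can find $\deg q+1$ points, at mutual distance $\gg P^5$, where $|q|^2$ is at most twice its mean over the regular integers. Lagrange interpolation at these points bounds $q'$. For regular $1\leq i\leq P^4$ it gives
$$
|\Theta_iF_v(k)-\zeta^iF_v(k)|^2\ll P^{-2}\,\E_{1\leq i'\leq P^5}|\Theta_{i'}F_v(k)|^2+Q^{-\infty}.
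$$
If $F_v(k)\neq0$, a proportion $O(1/P)$ of the $i\in\mathcal I$ are irregular at $k$. Summing over $k$ we get $\E_{i\in\mathcal I}\|\Theta_iF_v-\zeta^iF_v\|^2\ll P^{-1}\|F_v\|^2+Q^{-\infty}$. Finally, $\|\Theta_i^*f-\zeta^{-i}f\|^2\leq2\|f\|\,\|\Theta_if-\zeta^if\|$ because $\Theta_i$ is a contraction.
\end{proof}

\section{Cauchy inequality and differencing}

We now compare $F_v$ and $F_{v'}$, using two lemmas which will be proved in Section \ref{sums}.

Identify $(w_2,\dots,w_n)$ with the polynomial $w_n+w_{n-1}X+\dots+w_2X^{n-2}$. For $p\mid\mu$, the matrix $\tau$ acts on vectors modulo $e_1$ as multiplication by $X$ modulo $X^{n-1}$. The matrix $J$ acts by $C\mapsto(C-C(0))/X$. For polynomials $B$, $C$ of degree at most $n-2$ with $C(0)\neq0$, put
$$
C_\xi=(1-\xi D)^{-1}C,\qquad B_\xi=(1-\xi D)^{-1}B,\qquad h_{B,C}(\xi)=[X^{n-2}]\frac{B_\xi}{C_\xi}.
$$
Here $[X^j]$ denotes a coefficient of a power series in $X$. Thus $h_{B,C}$ is a rational function of $\xi$ of bounded degree.

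\begin{lemma}\label{pole}
Let $\F$ be an algebraically closed field and let $D\neq0$ be a linear combination of $J,\dots,J^{n-2}$. There is a nonzero polynomial $\mathcal R_D$ of degree $O_n(1)$ in the coefficients of $C$ with the following property. If $\mathcal R_D(C)\neq0$, then $C(0)\neq0$, and $h_{B,C}$ is not a polynomial for any $B\notin\F C$.
\end{lemma}

\begin{lemma}\label{vdc}
Let $p_0,\dots,p_l$ be distinct primes in $[P,2P]$. Let $h\in\F_{p_0}(\xi)$ have bounded degree and not be a polynomial. For $1\leq j\leq l$ let $A_j(i)$, $i\in\Z$, be contractions on a Hilbert space, with period $p_j^2$. Then, omitting the poles of $h$,
$$
\Bigl\|\E_{1\leq i\leq P^4}\;e\bigl(h(i)/p_0\bigr)\,A_1(i)\otimes\dots\otimes A_l(i)\Bigr\|\ll_{l,\deg h}P^{-2^{-l-1}}.
$$
\end{lemma}

Say that $v$ is \emph{degenerate} at $p\mid\mu$ if $x(v)\bmod p$ lies in $\F_pv+E_p$. Wherever $D$ is defined, this is equivalent to $D\equiv0\bmod p$.

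\begin{lemma}\label{pair}
Suppose that $F_v$ and $F_{v'}$ are nonzero, and that neither $v$ nor $v'$ is degenerate at the prime $p_0\mid\mu$. For $k$ in the support of $F_v$, form $t$, $z$, $D$ from $v$ at $p_0$, and let $C$ be the polynomial attached to $t^{-1}v'kz^{-1}\bmod p_0$. Let $\mathcal E$ be the set of such $k$ with $\mathcal R_D(C)=0$. Then
$$
\langle F_v,F_{v'}\rangle\ll\left(P^{-2\sigma}\|F_v\|+\|1_{\mathcal E}F_v\|\right)\|F_{v'}\|+Q^{-\infty}.
$$
\end{lemma}

\begin{proof}
We mark objects attached to $v'$ with a prime. Let $\Xi_j$ be $\Theta'_{p_0j}$ with its factor at $p_0$ replaced by multiplication by
$$
\psi_{p_0}(-p_0jMw_2'/s^2)=e(cjw_2'/p_0).
$$
Here $p_0\nmid c$, and the multiplier is $0$ where $w'$ is undefined. By \eqref{diagonal}, $\Xi_jF_{v'}=\Theta'_{p_0j}F_{v'}$. Lemma \ref{invariant} for $v'$ and Cauchy's inequality give
$$
|\langle F_v,F_{v'}\rangle|^2\ll\|F_{v'}\|^2\left(\E_{1\leq j,j'\leq p_0}|\langle\Xi_j\Xi_{j'}^*F_v,F_v\rangle|+P^{-1/2}\|F_v\|^2\right)+Q^{-\infty}.
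$$
The terms $j=j'$ are acceptable. For the others, Lemma \ref{invariant} for $v$ lets us replace $\Xi_j\Xi_{j'}^*$ by
$$
\E_{1\leq i\leq P^4}\;\Theta_i\Xi_j\Xi_{j'}^*\Theta_i^*,
$$
at a cost of $O(P^{-1/4}\|F_v\|^2)+Q^{-\infty}$.

Each term here is a tensor product of contractions, and the factor at $p$ has period $p^2$. The factor at $p_0$ is multiplication by $e(c(j-j')w_2'/p_0)$, evaluated at $kz^{-1}\kappa z$. To compute it, let $B$ be the polynomial attached to $t^{-1}x'kz^{-1}$. Since $v'$ is not degenerate, $B$ is not a multiple of $C$. At the point $kz^{-1}\kappa z$ the vectors $v'$ and $x'$ give the polynomials $C_{iM}$ and $B_{iM}$, both multiplied by the same unit modulo $X^{n-1}$. Forming $w'$ amounts to dividing the second by the first. So, for $k\notin\mathcal E$ in the support of $F_v$ and for $i$ outside $O(1)$ classes modulo $p_0$, the multiplier is
$$
e\bigl(c(j-j')h_{B,C}(iM)/p_0\bigr).
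$$
By Lemma \ref{pole} this rational function is not a polynomial. We fix $k_{p_0}$ and apply Lemma \ref{vdc} with $l=\ell-1$, and on $\mathcal E$ we use the trivial bound. This gives $\langle\Xi_j\Xi_{j'}^*F_v,F_v\rangle\ll P^{-4\sigma}\|F_v\|^2+\|1_{\mathcal E}F_v\|^2+Q^{-\infty}$, as required.
\end{proof}

\section{Proof of Proposition \ref{prop}}

For $g=(g_\infty,k)$ let $\lambda_1\leq\dots\leq\lambda_n$ be the successive minima of $\Z^ng_\infty$, and let $E_p=\F_pe_1k_p^{-1}$ for $p\mid\mu$. Fix a large constant $C_0$. Let $\mathcal B$ be the set of $g$ for which at least one of the following holds.
\begin{itemize}
\item[(a)] $\lambda_1<P^{-1/n}$.
\item[(b)] For some $\mu'\mid\mu$ with at least $\ell/2$ prime factors, there is a nonzero $x\in\Z^n$ which reduces into $E_p$ for all $p\mid\mu'$ and satisfies $|xg_\infty|^2\leq C_0\mu'RY^{1/(n-1)}$.
\end{itemize}
The vectors in (b) lie in a sublattice of index $\mu'^{\,n-1}$, and $\mu'\geq Y^2$ by \eqref{sizes}. Also
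$$
\mu'^{\,1-n/2}R^{n/2}Y^{n/(2n-2)}\ll Y^{-1+1/12+3/4}\leq P^{-1}.
$$
So Lemma \ref{lattice} gives $\int_{\mathcal B}|\phi|^2\ll P^{-1}\|W\|^2$.

The number $\mathcal N(g)$ of $v$ with $|vg_\infty|\ll R$ is $\ll\prod(1+R/\lambda_i)\ll R^n+(R/\lambda_1)^{n-1}$. Lemma \ref{lattice}, applied dyadically in $\lambda_1$, shows that $\int|\phi|^2\lambda_1^{1-n}\ll\|W\|^2$. Hence $\int_{\mathcal B}|\phi|^2\mathcal N\ll R^nP^{-1}\|W\|^2$. By Cauchy's inequality and Lemma \ref{period},
\begin{equation}\label{bad}
\int_{\mathcal B}|\phi|\sum_v|F_v|\ll P^{-1/2}R^{n/2}\|W\|\,\mathcal A^{1/2}\|K\|_N.
\end{equation}

Membership of $\mathcal B$ depends only on $g_\infty$ and the lines $E_p$. Fix data as in Section \ref{flows} lying outside $\mathcal B$. We claim that each $v$ with $F_v\neq0$ is degenerate at fewer than $\ell/2$ primes. Let $\mu'$ be the product of the primes at which it is degenerate. The vectors $v$ and $x(v)$ are independent modulo each $p\mid\mu$, so for $p\mid\mu'$ their span contains $E_p$. By \eqref{mink}, the plane lattice $(\Z v+\Z x(v))g_\infty$ has covolume $\ll R^2\rho\beta\ll RY^{1/(n-1)}$. The vectors which reduce into $E_p$ for all $p\mid\mu'$ form a sublattice of index $\mu'$. Its shortest vector satisfies the inequality in (b), and the claim follows.

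Thus for every pair $v,v'$ we can choose a prime $p_0$ to which Lemma \ref{pair} applies. Write $\mathcal E(v,v')$ for the exceptional set. As $\lambda_n\ll\lambda_1^{1-n}\leq P$ and $R\gg P^3$, each class modulo $p_0$ contains $O((R/P)^n)$ of the vectors $v'$. For fixed $v$, $k$ and $p_0$, the equation $\mathcal R_D(C)=0$ holds for $O(P^{n-1})$ classes. There are only $\ell$ choices of $p_0$, so
$$
\sum_{v'}\|1_{\mathcal E(v,v')}F_v\|^2\ll R^nP^{-1}\|F_v\|^2.
$$
Summing Lemma \ref{pair} over the $O(R^n)$ values of each of $v$ and $v'$, we obtain
$$
\Bigl\|\sum_vF_v\Bigr\|^2\ll R^nP^{-2\sigma}\sum_v\|F_v\|^2+Q^{-\infty}.
$$

Now integrate over the fixed data and apply Cauchy's inequality, using $\int|\phi|^2\ll\|W\|^2$. Together with \eqref{bad} and Lemma \ref{period} this yields
$$
\mathcal A\,|\mathcal S(N)|\ll P^{-\sigma}R^{n/2}\|W\|\,\mathcal A^{1/2}\|K\|_N+Q^{-\infty}\ll Q^\varepsilon P^{-\sigma}(R^n\Delta)^{1/2}\mathcal A\,\|K\|_N+Q^{-\infty}.
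$$
Since $R^n\Delta=N$, this is Proposition \ref{prop}.

\section{Character sums}\label{sums}

It remains to show that our phases have poles, and that a pole forces cancellation.

\begin{proof}[Proof of Lemma \ref{pole}]
When $C(0)\neq0$, we can write $h_{B,C}$ with denominator $C_\xi(0)^{n-1}$, and then numerator and denominator have degree less than $n^2$. So $h_{B,C}$ is a polynomial exactly when its Taylor coefficients of orders $n^2,\dots,2n^2$ vanish. These coefficients are linear in $B$, and are polynomials of bounded degree in $C$ and $1/C(0)$. They vanish for $B=C$. It is therefore enough to find one $C$ for which this linear system has kernel $\F C$. We can then take for $\mathcal R_D$ a minor of size $n-2$, multiplied by a power of $C(0)$.

Write $D=\sum_{j=a}^{n-2}d_jJ^j$ with $d_a\neq0$, and put $q=\lfloor(n-2)/a\rfloor\geq1$. Choose $C=\sum c_jX^j$ of degree exactly $aq$ such that
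\begin{itemize}
\item[(i)] $C_\xi(0)$ has $q$ distinct nonzero roots;
\item[(ii)] $[X]C_\xi$ vanishes at none of them;
\item[(iii)] $\sum d_jc_{j-1}\neq0$.
\end{itemize}
Each condition is generic among polynomials of degree at most $aq$. For (i), the forms $C\mapsto(D^jC)(0)$ with $0\leq j\leq q$ are linearly independent. For (ii), the map $C\mapsto C_\xi$ is bijective for each $\xi$, so the pairs $(C,\xi)$ with $X^2\mid C_\xi$ have codimension two. For (iii), the coefficient of $c_{a-1}$ is nonzero.

Suppose that $h_{B,C}$ is a polynomial, and let $\xi_0$ be a root in (i). In $\F[[X,\xi-\xi_0]]$, the element $C_\xi$ is a unit times $\xi-\varphi(X)$, where $\varphi(0)=\xi_0$, and $\varphi'(0)\neq0$ by (ii). Thus $B_\xi/C_\xi$ differs from $\varrho(X)/(\xi-\varphi(X))$ by a power series, where $\varrho$ is a unit times $B_{\varphi(X)}(X)$. The polar part of $h_{B,C}$ at $\xi_0$ is therefore
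$$
\sum_{j\geq0}(\xi-\xi_0)^{-j-1}\,[X^{n-2}]\,\varrho(X)(\varphi(X)-\xi_0)^j.
$$
If $\varrho$ had order $o\leq n-2$, the term $j=n-2-o$ would be nonzero. Hence $B_{\varphi(X)}(X)\equiv0\bmod X^{n-1}$.

Now $D^qC$ is a nonzero constant. Put $g=D^qB/D^qC$, a polynomial of degree at most $n-2-aq$. Then $B_\xi-gC_\xi$ has degree less than $q$ in $\xi$ and at most $n-2$ in $X$. It vanishes modulo $X^{n-1}$ at $q$ power series $\xi=\varphi(X)$ with distinct constant terms. By Vandermonde's determinant it is zero. So $B=gC$ and $D(gC)=g\,DC$. If $g$ had degree $l\geq1$ and leading coefficient $g_l$, then
$$
[X^{l-1}]\bigl(D(gC)-g\,DC\bigr)=g_l\sum d_jc_{j-1},
$$
which is nonzero by (iii). So $g$ is constant and $B\in\F C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{vdc}]
We use induction on $l$, and may assume that $P$ is large. For $l=0$ the claim follows from Weil's bound: the complete sum of $e(h(i)/p_0)$ is $O(\sqrt{p_0})$ for a nonconstant rational function of bounded degree.

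For $l\geq1$ write the summand as $\mathsf B(i)\otimes A_l(i)$. Shifting $i$ by $jp_l^2$, with $1\leq j\leq p_0$, fixes $A_l(i)$ and changes the average by $O(1/P)$. So we may replace $\mathsf B(i)$ by $\E_j\mathsf B(i+jp_l^2)$. Apply the resulting operator to a unit vector, discard the contraction $A_l(i)$, and use Cauchy's inequality. The square of its norm is then at most
$$
\E_{j,j'}\bigl\|\E_i\,\mathsf B(i+j'p_l^2)^*\,\mathsf B(i+jp_l^2)\bigr\|.
$$
The terms $j=j'$ contribute $O(1/P)$. Each other term has the shape considered in the lemma, with $l-1$ factors and with phase $h(\xi+jp_l^2)-h(\xi+j'p_l^2)$, apart from $O(1)$ classes modulo $p_0$. This phase is not a polynomial. If it were, the nonempty set of poles of $h$ in $\bar\F_{p_0}$ would be invariant under a nonzero translation, and so would have at least $p_0$ elements. The induction hypothesis bounds each such term by $O(P^{-2^{-l}})$, and taking square roots finishes the proof.
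\end{proof}

\end{document}
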